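\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DOM}{\mathcal{D}}
\newcommand{\TT}{\mathsf{T}}

\title[Quasinormal modes for stationary AdS black holes]
{Quasinormal modes for stationary AdS black holes: convergence to the real axis without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

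\begin{document}

\begin{abstract}
We consider massive scalar fields on stationary black holes which are asymptotic to global anti-de Sitter space of dimension $d+1$ and whose horizon Killing field is timelike in the exterior. We show that the null energy condition forces quasinormal modes to approach the real axis faster than any inverse power of the frequency. The rate is $\exp(-|\omega|^{1-2/d}/C)$ when the metric is analytic near infinity. No spatial symmetry is assumed. The modes form clusters around the anti-de Sitter frequencies, and we compute their limiting distribution within a cluster from the boundary stress tensor. In particular, the frequency shifts have the order predicted by Dias, Horowitz, Marolf and Santos, in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The quasinormal modes of a black hole are the poles of its meromorphically continued Green function --- see \cite{BCS} for their role in physics and \cite{War} for their definition in the asymptotically anti-de Sitter (AdS) setting. For Schwarzschild--AdS black holes, Gannot \cite{G14} proved that there are modes of angular momentum $\ell$ at distance $O(e^{-\ell/C})$ from the real axis, confirming a prediction of Festuccia--Liu \cite{FL}. Holzegel--Smulevici \cite{HS14} constructed exponentially accurate quasimodes for Kerr--AdS and deduced that waves decay no faster than logarithmically. The corresponding quasinormal modes were found in \cite{G17}. This slow decay is the basis of the conjecture that AdS black holes are nonlinearly unstable \cite{HS13}; see Kehle--Moschidis \cite{KM} for recent progress.

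All of these results use separation of variables. It has been conjectured that asymptotically AdS black holes in general have quasinormal modes converging rapidly to the real axis (see the introduction of \cite{G17}). Dias et al.\ \cite[Section 3]{DHMS} also predicted that on a general stationary background the frequencies differ from those of AdS by terms of order $\ell^{-(d-2)/2}$. In this paper we prove both statements for scalar fields, on the following class of black holes.

Let $d\geq 3$, and let $X$ be a compact connected $d$-manifold whose boundary is the disjoint union of $Y=S^{d-1}$ and a nonempty manifold $\Sigma$. Let $x\geq0$ be a defining function of $Y$. On $\RR_t\times X$ consider $g=x^{-2}\bar g$, where $\bar g$ is a $t$-independent Lorentzian metric, smooth up to the boundary, for which $dt$ is timelike. We make two assumptions.

\begin{enumerate}
\item[(A)] On a collar $[0,x_0)_x\times S^{d-1}_\theta$ of $Y$ there is a smooth tensor $h$ such that
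\[
\bar g=\bar g_0+x^d h,\qquad \bar g_0=-dt^2+\frac{dx^2}{1-x^2}+(1-x^2)\,d\Omega_{d-1}^2 .
\]
\end{enumerate}
The metric $x^{-2}\bar g_0$ is that of AdS, with $x=(1+r^2)^{-1/2}$. By a \emph{rotation} of $X$ we mean a vector field on $X$, tangent to $\Sigma$, which preserves $x$ and $\bar g$ and agrees on the collar with an infinitesimal rotation of $S^{d-1}$.
\begin{enumerate}
\item[(B)] There is a rotation $\Phi$, possibly zero, such that $\RR\times\Sigma$ is a future Killing horizon of $K=\partial_t+\Phi$ with positive surface gravity, and $\bar g(K,K)<0$ away from $\RR\times\Sigma$.
\end{enumerate}
Condition (A) is the standard falloff at infinity, and (B) is the Hawking--Reall condition \cite{HaR}, which excludes superradiance. Nothing is assumed about the topology of the horizon or about trapping in the interior. Schwarzschild--AdS is an example, and so is nonextremal Kerr--AdS strictly within the Hawking--Reall bound. With matter, Einstein's equations have infinite dimensional families of stationary black holes with the same conformal boundary \cite{CDK}, and static black holes with no continuous spatial isometry have been constructed numerically \cite{HeR}.

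The \emph{null energy condition} states that $\mathrm{Ric}_g(v,v)\geq0$ for all null vectors $v$. It holds in vacuum and for the usual matter models. For a unit speed great circle $\gamma$ of $S^{d-1}$, set
\[
T_\gamma(s)=h\big(\partial_t+\dot\gamma(s),\partial_t+\dot\gamma(s)\big)\big|_{x=0},\qquad
\EE(\gamma)=\int_0^\pi T_\gamma(s)\sin^d s\,ds .
\]
Up to a positive constant, $T_\gamma$ is the null component of the holographic stress tensor along $\gamma$. For Schwarzschild--AdS, where $-g_{tt}=r^2+1-\mu r^{2-d}$, we have $T_\gamma\equiv\mu$.

We study the Klein--Gordon equation $(\Box_g-m^2)\Psi=0$ with the Dirichlet condition at $Y$. The mass lies above the Breitenlohner--Freedman bound, so $\nu=(m^2+d^2/4)^{1/2}>0$. On AdS itself the frequencies are
\[
\lambda_k=k+\nu+d/2,\qquad k=\ell+2n\geq0 .
\]
Let $\HH_\ell$ be the space of spherical harmonics of degree $\ell$. Let $Q=-\partial_y^2+(\nu^2-\frac14)y^{-2}+y^2$ be the radial oscillator on $L^2(0,\infty)$, with the Friedrichs boundary condition, and define, in the sense of quadratic forms,
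\[
\mathcal B_\gamma=\frac1{4\pi}\int_0^{2\pi}T_\gamma(s)\,e^{isQ/2}\,y^d\,e^{-isQ/2}\,ds .
\]
We will see that $\mathcal B_\gamma$ is bounded below and has discrete spectrum. Finally, $d\gamma$ denotes the rotation invariant probability measure on unit speed great circles.

\medskip
\noindent
{\bf Main Theorem.} {\em Let $g$ satisfy {\rm (A)}, {\rm (B)} and the null energy condition. There are $c,C,k_0>0$ such that for each integer $k\geq k_0$ the disc $|\omega-\lambda_k|<1/4$ contains quasinormal modes
\[
\omega_{k,j},\qquad 1\leq j\leq N_k=\lfloor c\,k^{d-1-2/d}\rfloor,
\]
repeated at most according to multiplicity, which satisfy
\[
-\eta_k\leq\Im\omega_{k,j}\leq0,\qquad |\Re\omega_{k,j}-\lambda_k|\leq Ck^{1-d/2}(1+jk^{2-d})^{d/2}.
\]
Here $\eta_k=O(k^{-N})$ for every $N$. If $h$ is real analytic up to $x=0$, one can take $\eta_k=\exp(-k^{1-2/d}/C)$.

In addition, for every $f\in C_c(\RR)$,
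\[
\lim_{k\to\infty}\frac1{\dim\HH_k}\sum_{j}f\big(k^{d/2-1}(\lambda_k-\Re\omega_{k,j})\big)=\int\tr f(\mathcal B_\gamma)\,d\gamma .
\]

If $X$ has a nonzero rotation, then there are also quasinormal modes $\omega_k=k+O(1)$ with $-e^{-k/C}\leq\Im\omega_k\leq0$. This last statement needs neither analyticity nor the energy condition.}

\medskip

It follows that waves never decay at a uniform polynomial rate on such a black hole, whatever finite number of derivatives is lost. In the analytic case they decay no faster than a power of $\log t$ (Corollary \ref{cor:decay}). For Schwarzschild--AdS we obtain the leading frequency shift in all dimensions (Corollary \ref{cor:SAdS}). In \cite{G14} it was determined for $d=3,4$. We do not know whether the exponent $1-2/d$ can be improved in the absence of symmetry, and we do not claim that the $\omega_{k,j}$ are the only modes near the real axis.

The basic mechanism is as follows. A light ray close to the conformal boundary hops along a great circle. In spherical symmetry, conservation of angular momentum keeps it near the boundary. In general there is no such conservation law. The classical construction of quasimodes near a nonresonant elliptic ray \cite{Ral} does not apply either, since the linearized return map is the identity. The substitute is the gravitational time delay. A ray which leaves the boundary at a small angle $a$ returns late by $\frac12a^d\EE(\gamma)$, to leading order, and this delay is nearly conserved from one hop to the next. If $\EE>0$, the ray is confined. In Section \ref{s:delay} we prove that the null energy condition implies $\EE>0$. In Section \ref{s:quasi} we turn this into a G{\aa}rding inequality on an eigenspace of AdS, and from there into decay estimates in angular momentum and in $x$. Section \ref{s:res} passes from quasimodes to quasinormal modes.

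The relation between time delay and positivity of energy in AdS goes back to Woolgar \cite{Woo}, Gao--Wald \cite{GW} and Page--Surya--Woolgar \cite{PSW}. Kelly--Wall \cite{KW} and Iizuka--Ishibashi--Maeda \cite{IIM} derived nonstrict inequalities for null averages such as $\EE$ from the absence of shortcuts through the bulk. We need strict positivity, and we obtain it from a maximum principle in the spirit of Galloway's null splitting theorem \cite{Gal}. The analysis of clusters borrows Weinstein's averaging method \cite{Wei} and the weights of Combes--Thomas \cite{CT}. The final step adapts Tang--Zworski \cite{TZ} and Stefanov \cite{Ste}, as was done in \cite{G14,G17}, and relies on Warnick's redshift approach to the Green function \cite{War}.

\section{Black holes in anti-de Sitter spacetime}

\subsection{Klein--Gordon equation}

The substitution $\Psi=x^{(d-1)/2}u$ gives the equation
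\[
(-\Box_{\bar g}+W)u=0,\qquad W=m^2x^{-2}+x^{(d-1)/2}\,\Box_{\bar g}\,x^{-(d-1)/2}.
\]
By (A), we have $|dx|_{\bar g}^2=1-x^2+O(x^d)$ and $\Box_{\bar g}x=-d\cdot x+O(x^{d-1})$. Hence on the collar
\[
W-W_0\in x^{d-2}C^\infty,\qquad W_0=(\nu^2-\tfrac14)x^{-2}+\tfrac14(d-1)^2 .
\]
We define $L^2(X)$ using the volume density of $\bar g$. The Dirichlet condition is
\[
u\in H^1_Y=\{u\in H^1(X):u|_Y=0\},
\]
and no condition is imposed at $\Sigma$. Since $\nu>0$, Hardy's inequality $\int_0^a x^{-2}|u|^2dx\leq4\int_0^a|u'|^2dx$ controls the negative part of $W$ with room to spare.

Set $P(\omega)=e^{i\omega t}(-\Box_{\bar g}+W)e^{-i\omega t}$, acting on functions on $X$. The flow of $\Phi$ consists of isometries of the compact slice $X$, so $L^2(X)$ is the sum of the eigenspaces $L^2_\alpha$ of $-i\Phi$. We call them \emph{sectors}. When $\Phi=0$ there is only one. A \emph{quasinormal mode} is a pole of $P(\omega)^{-1}:L^2_\alpha\to H^1_Y$ for some $\alpha$. Meromorphy is proved in Section \ref{s:green}. Multiplicities are algebraic and are summed over sectors.

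We also use \emph{co-rotating coordinates}, obtained by pulling back under $(t,y)\mapsto(t,e^{t\Phi}y)$. In these coordinates $K=\partial_t$. Let $\hat P(\sigma)$ be the corresponding stationary operator, with domain $\DOM=\{u\in H^1_Y:\hat P(0)u\in L^2\}$. Then
\begin{equation}\label{eq:shift}
P(\omega)=\hat P(\omega-\alpha)\quad\text{on }L^2_\alpha .
\end{equation}
Since $K$ is timelike at $Y$, we have $\Omega:=\max_Y|\Phi|<1$. The eigenvalues of $-i\Phi$ on $\HH_\ell$ satisfy $|\alpha|\leq\Omega\ell$.

In the original coordinates, the spatial part of $\bar g_0$ is the round metric on the hemisphere $S^d_+$, with height function $x$. Its volume element is $dS=d\varrho\,d\theta$, where $d\varrho=(1-x^2)^{(d-2)/2}dx$. For functions supported in the collar, the sesquilinear form of $P(\omega)$ is $p^0_\omega+q_\omega$, with
\begin{align}
p^0_\omega(u,z)&=\int\big(\nabla u\cdot\nabla\bar z+(W_0-\omega^2)u\bar z\big)\,dS,\notag\\
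q_\omega(u,z)&=\int\big(x^db^{ij}\partial_iu\,\partial_j\bar z+x^{d-2}b\,u\bar z\big)\,dS.\label{eq:q}
\end{align}
The indices include $t$, with the convention $\partial_tu=-i\omega u$ and $\partial_t\bar z=i\omega\bar z$. The coefficients are real and smooth, and they are analytic if $h$ is. At $x=0$,
\begin{equation}\label{eq:b}
b^{ij}\xi_i\xi_j=-h(\xi^\sharp,\xi^\sharp)\quad\text{for every $\bar g_0$-null covector }\xi,
\end{equation}
because the variation of the volume density contributes a multiple of $\bar g_0^{ij}$.

\subsection{Positivity of the time delay}\label{s:delay}

The energy condition enters the paper only through the following result.

\begin{theo}\label{t:delay}
If $g$ satisfies {\rm (A)}, {\rm (B)} and the null energy condition, then $\min_\gamma\EE(\gamma)>0$.
\end{theo}

\begin{proof}
We use co-rotating coordinates. Both $\partial_t$ and $dt$ are timelike over $X\setminus\Sigma$. So for each nonzero tangent vector $v$ there is a unique $|v|_F>0$ such that $|v|_F\partial_t+v$ is null. This is the Fermat metric, a nonreversible Finsler metric on $X\setminus\Sigma$. Let $d_F$ be the distance it defines, where curves are allowed to run along $Y$. Every curve lifts to a null curve along which $t$ increases by the length. The projection of a timelike curve is strictly shorter than its increment of $t$.

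\emph{Step 1: the horizon is far away.} Let $\rho$ be a defining function of $\Sigma$. Near $\Sigma$, the maximum of $d\rho/dt$ over future causal directions is a smooth function. It vanishes at $\Sigma$, since the horizon is a future null boundary. Thus $d\rho/dt\leq C\rho$ along causal curves, and $d_F(y,q)\to\infty$ as $y\to\Sigma$, for each fixed $q\in X\setminus\Sigma$. In particular, curves of bounded length which end at $q$ stay in a compact subset of $X\setminus\Sigma$, and minimizing curves exist.

\emph{Step 2: a superharmonic function.} Let $\mathsf L$ be $\Box_g$ acting on $t$-independent functions. It is elliptic in the interior $X^\circ$ and annihilates constants. For $p,q\in Y$, put
\[
w(y)=d_F(p,y)+d_F(y,q).
\]
We claim that $\mathsf Lw\leq0$ in $X^\circ$ in the barrier sense. That is, for each $y\in X^\circ$ and $\epsilon>0$ there is a smooth $f\geq w$ near $y$ with $f(y)=w(y)$ and $\mathsf Lf(y)\leq\epsilon$.

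Take a minimizer from $p$ to $y$, and consider the lift of the part after its last contact with $Y$. No two points of this lift can be joined by a timelike curve. It is therefore a null geodesic, and none of its points is conjugate to the endpoint \cite[Section 4.5]{HE}. Normalize the affine parameter by $g(\dot c,K)=-1$. This parameter is comparable to $\int x^{-2}dt$, and $x=O(t-t_0)$ near the time $t_0$ of the last contact. Hence the geodesic is complete to the past.

Choose a point on it at affine distance $R$ before the endpoint. Near the endpoint, the future light cone of this point is a smooth null hypersurface. It is transversal to $K$, so it is a graph $t=f_+$. We have $f_+\geq d_F(p,\cdot)$, with equality at $y$. The function $t-f_+$ solves the eikonal equation, and $-\nabla(t-f_+)$ is the generator of the cone with our normalization. The Raychaudhuri equation and the null energy condition bound its expansion:
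\[
\mathsf Lf_+-\Box_gt=-\Box_g(t-f_+)\leq(d-1)/R\quad\text{at }y .
\]
Reversing time gives $f_-\geq d_F(\cdot,q)$, with equality at $y$, such that $\mathsf Lf_-+\Box_gt\leq(d-1)/R$ at $y$. The claim follows with $f=f_++f_-$ and $R$ large.

\emph{Step 3: a lower bound.} By the triangle inequality, $w\geq d_F(p,q)$. If equality held at an interior point, Calabi's strong maximum principle \cite{Cal} would make $w$ constant, contradicting Step 1. So $w>d_F(p,q)$ in $X^\circ$, and every minimizer from $p$ to $q$ lies in $Y$.

From (A) we compute $\mathsf Lx^a=a(a-d)x^a+O(x^{a+2})$. Therefore $\mathsf L(x^d+x^{d+1})>0$ for $0<x\leq x_1$, if $x_1$ is small. For small $c>0$, the function $w-d_F(p,q)-c(x^d+x^{d+1})$ is nonnegative at $x=0$ and at $x=x_1$. By Step 2 it has no minimum in between. Thus
\begin{equation}\label{eq:hopf}
w\geq d_F(p,q)+cx^d\quad\text{for }x\leq x_1 .
\end{equation}

\emph{Step 4: an upper bound.} Fix $\gamma$. Let $p,q\in Y$ be the projections along $K$ of the points with original coordinates $(0,\gamma(0))$ and $(\pi,\gamma(\pi))$. These points are joined by a null curve in $\RR\times Y$. They are not joined by a timelike one there, since $\gamma(0)$ and $\gamma(\pi)$ are antipodal. As $K$ is timelike and minimizers lie in $Y$, we get $d_F(p,q)=\pi$.

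View $S^d_+$ as a subset of $\RR^{d+1}$, with pole $e_{d+1}$. For small $a>0$, the same two points are joined by the $\bar g_0$-null geodesic
\[
c(s)=\big(s,\ \cos s\,\gamma(0)+\sin s\,(\cos a\,\dot\gamma(0)+\sin a\,e_{d+1})\big),\qquad 0\leq s\leq\pi .
\]
Along it $x=\sin a\sin s$, and
\[
\bar g(\dot c,\dot c)=a^d\,T_\gamma(s)\sin^ds+O(a^{d+1}),\qquad \bar g(\dot c,K)=-e+O(a).
\]
Here $e=-\bar g_0(\partial_t+\dot\gamma,K)$ is positive, and it is independent of $s$ because $K$ is a Killing field of $\bar g_0$. So $\dot c+\tau K$ is null for some $\tau=a^dT_\gamma(s)\sin^ds/(2e)+O(a^{d+1})$, and the projection of $c$ has length
\[
\int_0^\pi(1+\tau)\,ds=\pi+\frac{a^d}{2e}\,\EE(\gamma)+O(a^{d+1}).
\]
This length bounds $w$ from above at the midpoint, where $x=\sin a$. Comparing with \eqref{eq:hopf} and letting $a\to0$ gives $\EE(\gamma)>0$. The minimum over $\gamma$ is positive by compactness.
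\end{proof}

\section{Quasimodes}\label{s:quasi}

In this section we use the original coordinates, and norms are taken on $S^d_+$ or on $S^{d-1}$. Except in Section \ref{s:rot}, we assume that $\min\EE>0$.

\subsection{The model operator}

Let $A>0$ be the square root of $-\Delta_{S^d}+W_0$, with form domain $H^1_0(S^d_+)$. Thus $p^0_\omega(u,z)=\langle Au,Az\rangle-\omega^2\langle u,z\rangle$. When $\nu=0$, the function $x^{1/2}$ is a positive supersolution of $-\Delta_{S^d}+W_0$. This gives the Hardy inequalities
\begin{equation}\label{eq:hardy}
\|\nabla u\|+\|x^{-1}u\|\leq C\|Au\|,\qquad \int\frac{|\nabla_\theta u|^2}{1-x^2}\,dS\leq\|Au\|^2 .
\end{equation}
The operator $A$ equals $\lambda_{\ell+2n}$ on $\phi_{n,\ell}\otimes\HH_\ell$, where
\[
\phi_{n,\ell}=c_{n,\ell}\,x^{\nu+1/2}(1-x^2)^{\ell/2}P_n^{(\nu,\ell_*)}(1-2x^2),\qquad \ell_*=\ell+d/2-1 .
\]
Here $P_n^{(\nu,\ell_*)}$ is a Jacobi polynomial, and $c_{n,\ell}>0$ is chosen so that $(\phi_{n,\ell})_{n\geq0}$ is an orthonormal basis of $L^2(d\varrho)$. Let $e_n$ be the normalized eigenfunction of $Q$ with eigenvalue $4n+2\nu+2$, chosen positive near $y=0$. For large $k$ and $n,n'\leq k^{1-2/d}$, write
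\[
\phi_n=\phi_{n,k-2n},\qquad \rho_n=\frac{n+1}k,\qquad M_{nn'}=\int x^d\phi_n\phi_{n'}\,d\varrho .
\]
Finally, let $c_j=\pi^{-1}\int_0^\pi e^{2ijs}\sin^ds\,ds$. These numbers are real and even in $j$.

\begin{lem}\label{l:radial}
\begin{enumerate}
\item For $p\geq2$,
\[
\int x^p\phi_n^2\,d\varrho\leq C_p\rho_n^{p/2},\qquad \int x^p\big((1-x^2)(\phi_n')^2+x^{-2}\phi_n^2\big)\,d\varrho\leq C_pk^2\rho_n^{p/2+1}.
\]
\item For fixed $j$ we have $(4\rho_n)^{-d/2}M_{n,n+j}\to c_j$ as $n\to\infty$, uniformly in $k$.
\item For fixed $n,n'$ we have $k^{d/2}M_{nn'}\to\langle y^de_n,e_{n'}\rangle$ as $k\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The contiguous relation \cite[18.9.5]{DLMF} reads
\begin{equation}\label{eq:contig}
\sqrt{1-x^2}\,\phi_{n,\ell}=a_n\phi_{n,\ell+1}+a_n'\phi_{n-1,\ell+1},
\end{equation}
where $a_n,a_n'\geq0$ and, with $l=2n+\nu+\ell_*$,
\[
a_n^2=\frac{(n+\nu+\ell_*+1)(n+\ell_*+1)}{(l+1)(l+2)},\qquad (a_n')^2=\frac{n(n+\nu)}{l(l+1)} .
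\]
Taking inner products of \eqref{eq:contig} with itself gives
\begin{equation}\label{eq:rec}
x^2\phi_{n,\ell}=\big(1-a_n^2-(a_n')^2\big)\phi_{n,\ell}-a_na_{n+1}'\phi_{n+1,\ell}-a_{n-1}a_n'\phi_{n-1,\ell}.
\end{equation}
For $n=o(k)$ and $\ell=k(1+o(1))$, the three coefficients are $k^{-1}(1+o(1))$ times
\[
2n+\nu+1,\qquad -\sqrt{(n+1)(n+1+\nu)},\qquad -\sqrt{n(n+\nu)} .
\]
Iterating \eqref{eq:rec} and interpolating proves the first bound in (1), in fact for all $p\geq0$ and all such $\ell$. For the second bound, multiply the eigenvalue equation by $x^p\phi_n$ and integrate by parts. Then use $|\Delta_{S^d}x^p|\leq Cx^{p-2}$, $\lambda_k^2-(k-2n)^2\leq Ck^2\rho_n$ and $k\rho_n\geq1$.

By \eqref{eq:contig} and the moment bounds, $\|\phi_{n,\ell+1}-\phi_{n,\ell}\|\leq C\rho_n$. So in (2) we may replace $\phi_{n+j}$ by $\phi_{n+j,\ell}$, where $\ell=k-2n$. As $n\to\infty$, the coefficients in \eqref{eq:rec}, divided by $4\rho_n$, tend to the Fourier coefficients of $\sin^2s$. Therefore
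\[
\int f\Big(\frac{x^2}{4\rho_n}\Big)\phi_{n,\ell}\,\phi_{n+j,\ell}\,d\varrho\longrightarrow\frac1\pi\int_0^\pi f(\sin^2s)e^{2ijs}\,ds
\]
for every polynomial $f$. The method of moments, applied to the positive measures $(\phi_{n,\ell}\pm\phi_{n+j,\ell})^2d\varrho$, extends this to continuous $f$ of polynomial growth. This proves (2).

Part (3) follows from (1) and the classical limit of Jacobi to Laguerre polynomials, which gives $k^{-1/4}\phi_n(k^{-1/2}y)\to e_n(y)$.
\end{proof}

\subsection{The reference problem}\label{s:ref}

Let $\epsilon>0$ be small, and set
\[
\delta=\epsilon k^{-1/d},\qquad J=\epsilon k\delta^2=\epsilon^3k^{1-2/d}.
\]
In this subsection and the next, the constants $c,C$ do not depend on $\epsilon$. We take $k$ large depending on $\epsilon$, and $o(1)$ refers to $k\to\infty$. Throughout, $|\omega-\lambda_k|\leq1/4$.

Write $u=\sum u_\ell$ for the decomposition into spherical harmonics. Define
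\[
\VV=\{u\in H^1_0(S^d_+):u_\ell=0\text{ for }|\ell-k|>J\},\qquad \CC=\bigoplus_{0\leq n\leq J/2}\phi_n\otimes\HH_{k-2n}.
\]
Then $\CC$ is the eigenspace of $A$ in $\VV$ with eigenvalue $\lambda_k$. Let $\CC'$ be its $L^2$-orthogonal complement in $\VV$. Let $q^\sharp_\omega$ be the integral \eqref{eq:q} restricted to $x<\delta$. The \emph{reference problem} is the form $p^\sharp_\omega=p^0_\omega+q^\sharp_\omega$ on $\VV$. It is Hermitian for real $\omega$. All of these objects are invariant under $\Phi$.

We measure functions by
\[
\|u\|_*^2=\big\langle(|A^2-\lambda_k^2|+k)u,u\big\rangle,\qquad [u]^2=\int_{x<\delta}x^d\big(|\nabla u|^2+k^2|u|^2+x^{-2}|u|^2\big)\,dS .
\]
Note that $[u]^2=\sum[u_\ell]^2$. Since $\|Au\|^2+k^2\|u\|^2\leq Ck\|u\|_*^2$ and $k\delta^d=\epsilon^d$, it follows from \eqref{eq:hardy} that
\begin{equation}\label{eq:small}
|q^\sharp_\omega(u,z)|\leq C[u][z],\qquad [u]\leq C\epsilon^{d/2}\|u\|_* .
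\end{equation}
On $\CC'$ the operator $|A^2-\omega^2|$ is comparable to $|A^2-\lambda_k^2|+k$. By \eqref{eq:small} and a Neumann series, for each $v\in\CC$ there is a unique $v'\in\CC'$ such that $p^\sharp_\omega(v+v',z)=0$ for all $z\in\CC'$. It satisfies $\|v'\|_*\leq C\epsilon^{d/2}[v]$. Define operators on $\CC$ by
\[
\langle B(\omega)v,z\rangle=-q^\sharp_\omega(v+v',z),\qquad F(\omega)=\lambda_k^2-\omega^2-B(\omega).
\]
Then $p^\sharp_\omega(v+v',\cdot)$ vanishes on $\VV$ precisely when $F(\omega)v=0$. The operator $B(\omega)$ is holomorphic in $\omega$ and self-adjoint for real $\omega$. It satisfies
\begin{equation}\label{eq:Bbound}
|\langle B(\omega)v,z\rangle|\leq C[v][z]\leq C\epsilon^dk\|v\|\|z\| .
\end{equation}

Let $\NN$ act on the $n$th summand of $\CC$ as $(n+1)^{d/2}$. For $v=\sum\phi_n\otimes f_n$, put
\[
\tn v^2=k^{2-d/2}\langle\NN v,v\rangle=k^2\sum\rho_n^{d/2}\|f_n\|^2 .
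\]
Lemma \ref{l:radial}(1) gives $[v]\leq C\tn v$.

Let $\Lambda$ be the operator on $S^{d-1}$ equal to $\ell$ on $\HH_\ell$, and let $\Pi_\ell$ be the projection onto $\HH_\ell$. Then $\Lambda$ is a pseudodifferential operator with principal symbol $|\xi|$. Fix a self-adjoint classical pseudodifferential operator $\TT$ of order zero whose principal symbol at $(\gamma(0),\dot\gamma(0))$ is $T_\gamma(0)$. Since $[\Lambda,[\Lambda,\TT]]$ is bounded,
\begin{equation}\label{eq:Tdecay}
\|\Pi_{\ell'}\TT\Pi_\ell\|\leq C(1+|\ell-\ell'|)^{-2}.
\end{equation}
The leading part of $B(\omega)$ is the operator $B_0$ defined, for $z=\sum\phi_n\otimes f_n'$, by
\[
\langle B_0v,z\rangle=k^2\sum_{n,n'}M_{nn'}\langle\TT f_n,f'_{n'}\rangle=k^2\int x^d\,\langle\TT v(x),z(x)\rangle\,d\varrho .
\]

\begin{lem}\label{l:leading}
Let $v,z\in\CC$, where $v$ has only components with $n\leq n_1\leq J/2$. Put $r_1=(n_1+1)/(k\delta^2)\leq\epsilon$. Then both $\langle B(\omega)v,z\rangle$ and $-q^\sharp_\omega(v,z)$ differ from $\langle B_0v,z\rangle$ by at most $(Cr_1^{1/2}+o(1))\tn v\,\tn z$.
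\end{lem}

\begin{proof}
We have $\rho_n\leq J/k=o(1)$. By Lemma \ref{l:radial}(1), the terms of $q^\sharp_\omega$ which contain $\partial_x$ or $b$ contribute $o(1)\tn v\,\tn z$. So does the error made by freezing $b^{ij}$ at $x=0$. On the degrees which occur in $\CC$, both $\omega/k$ and $(1+\Lambda)/k$ equal $1+o(1)$. By \eqref{eq:b}, for each $x$ the remaining integral over the sphere is therefore
\[
-k^2x^d\big(\langle\TT v(x),z(x)\rangle+o(1)\|v(x)\|\|z(x)\|\big).
\]
Extending the $x$ integral beyond $\delta$ costs $Cr_1^{1/2}\tn v\,\tn z$, because
\[
\int_{x>\delta}x^d\phi_n^2\,d\varrho\leq C\delta^{-2}\rho_n^{d/2+1}.
\]
This proves the statement about $q^\sharp_\omega$.

Next, in \eqref{eq:q} place the whole weight $x^d$ on $v$, and use Lemma \ref{l:radial}(1) with $p=2d$. For $z'\in\CC'$ we obtain
\[
|q^\sharp_\omega(v,z')|\leq C(k\rho_{n_1}^{d/2})^{1/2}\tn v\,\|z'\|_*,\qquad k\rho_{n_1}^{d/2}=\epsilon^dr_1^{d/2}\leq r_1 .
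\]
Thus $\|v'\|_*\leq Cr_1^{1/2}\tn v$, and \eqref{eq:small} gives the required bound for $q^\sharp_\omega(v',z)$.
\end{proof}

The function $T_\gamma$ may change sign. The next inequality needs only the positivity of its average $\EE$.

\begin{lem}\label{l:garding}
For small $\epsilon$ and real $\omega$, both $\langle B(\omega)v,v\rangle$ and $-q^\sharp_\omega(v,v)$ lie between
\[
c\tn v^2-Ck^{2-d/2}\|v\|^2\qquad\text{and}\qquad C\tn v^2 .
\]
\end{lem}

\begin{proof}
The upper bound is already known. By Lemma \ref{l:leading}, it suffices to prove the lower bound for $B_0$. Put
\[
\psi_n=(4\rho_n)^{d/4}f_n,\qquad \psi=\sum\psi_n\in L^2(S^{d-1}),\qquad \tilde M_{nn'}=(16\rho_n\rho_{n'})^{-d/4}M_{nn'} .
\]
Then $\tn v^2=2^{-d}k^2\|\psi\|^2$ and $k^{-2}\langle B_0v,v\rangle=\sum\tilde M_{nn'}\langle\TT\psi_n,\psi_{n'}\rangle$.

By Lemma \ref{l:radial}, the numbers $\tilde M_{nn'}$ are bounded, and $\tilde M_{n,n+j}\to c_j$ as $n\to\infty$. Together with \eqref{eq:Tdecay} and Schur's test, this shows that for each $\eta>0$ there is an $n_0$ such that replacing $\tilde M_{nn'}$ by $c_{n-n'}$ changes the sum by at most
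\[
\eta\|\psi\|^2+C\sum_{n\leq n_0}\|\psi_n\|^2\leq\eta\|\psi\|^2+C_\eta k^{-d/2}\|v\|^2 .
\]
Since $e^{-is\Lambda}\psi=e^{-isk}\sum e^{2ins}\psi_n$, we have
\[
\sum c_{n-n'}\langle\TT\psi_n,\psi_{n'}\rangle=\langle\bar\TT\psi,\psi\rangle,\qquad \bar\TT=\frac1\pi\int_0^\pi e^{is\Lambda}\TT e^{-is\Lambda}\sin^ds\,ds .
\]
By Egorov's theorem, $\bar\TT$ is a pseudodifferential operator of order zero with principal symbol $\EE/\pi$. All degrees occurring in $\psi$ are at least $k-J$. So G{\aa}rding's inequality gives $\langle\bar\TT\psi,\psi\rangle\geq c\|\psi\|^2$ for large $k$. Now take $\eta=c/2$.
\end{proof}

By \eqref{eq:Bbound} and Cauchy's estimates, for small $\epsilon$ and real $\omega$ with $|\omega-\lambda_k|\leq1/8$,
\begin{equation}\label{eq:mono}
k\leq-F'(\omega)\leq3k,\qquad \|F''(\omega)\|\leq Ck .
\end{equation}
Moreover $F(\lambda_k-\frac18)>0>F(\lambda_k+\frac18)$. Let $\beta_1(\omega)\leq\beta_2(\omega)\leq\cdots$ be the eigenvalues of $B(\omega)$. For each $j$, the equation
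\[
\lambda_k^2-\omega^2=\beta_j(\omega)
\]
then has a unique solution $\omega^\sharp_j$ in this interval. Each value $\omega^\sharp_j$ occurs $\dim\ker F(\omega^\sharp_j)$ times.

Every summand of $\CC$ has dimension comparable to $k^{d-2}$. Hence Lemma \ref{l:garding} and the min-max principle give
\begin{equation}\label{eq:roots}
c\,(jk^{2-d})^{d/2}-C\leq k^{d/2-2}\big(\lambda_k^2-(\omega^\sharp_j)^2\big)\leq C(1+jk^{2-d})^{d/2}.
\end{equation}
We keep the roots with $j\leq N_k=\lfloor c_*Jk^{d-2}\rfloor$, where $c_*>0$ is a small constant.

\subsection{Agmon estimates}

Call a sequence $\eta_k$ \emph{negligible} if it is $O(k^{-N})$ for every $N$. In the analytic case we require in addition that it be $O(\exp(-ak^{1-2/d}))$ for some $a>0$. In this subsection,
\[
\omega=\omega^\sharp_j,\quad j\leq N_k,\qquad v\in\ker F(\omega),\quad\|v\|\leq1,\qquad u=v+v' .
\]
Note that $\|u\|\leq C$. We first show that the truncation in angular momentum is harmless.

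\begin{lem}\label{l:angular}
If $\epsilon$ and $c_*$ are small, there is a negligible $\eta_k$ such that $|p^\sharp_\omega(u,z)|\leq\eta_k[z]$ for all $z\in H^1_0(S^d_+)$.
\end{lem}

\begin{proof}
Express the angular derivatives in \eqref{eq:q} through the rotation fields of $S^{d-1}$, which preserve each $\HH_\ell$. Multiplication by a polynomial of degree less than $|\ell-\ell'|$ does not couple $\HH_\ell$ to $\HH_{\ell'}$. Approximating the coefficients by polynomials in $\theta$, uniformly in $x$, we obtain
\begin{equation}\label{eq:offdiag}
|q^\sharp_\omega(U_\ell,z_{\ell'})|\leq\kappa(|\ell-\ell'|)\,[U_\ell]\,[z_{\ell'}]
\end{equation}
for all $U$ and $z$. Here $\kappa$ decays faster than any power, and exponentially in the analytic case.

Let $\mathsf w(i)=(1+\vartheta i)^N$ with $N$ arbitrary, or $\mathsf w(i)=e^{\vartheta i}$ in the analytic case. In both cases $\mathsf w$ is increasing and submultiplicative. Let $w$ be the operator which multiplies the component of degree $\ell$ by $\mathsf w((|\ell-k|-J/4)_+)$. It commutes with $A$. By \eqref{eq:offdiag} and Schur's test, the form $q^w(U,z)=q^\sharp_\omega(w^{-1}U,wz)$ satisfies
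\[
|q^w(U,z)-q^\sharp_\omega(U,z)|\leq\eta[U][z],\qquad \eta=2\sum_{i\geq1}\kappa(i)(\mathsf w(i)-1).
\]
We make $\eta$ as small as we like by choosing $\vartheta$ small, independently of $k$.

Put $V=wv\in\CC$, $V'=wv'\in\CC'$ and $U=V+V'$. Then $p^0_\omega(U,z)+q^w(U,z)=0$ for all $z\in\VV$. Taking $z=\sgn(A-\lambda_k)V'$ and using \eqref{eq:small} gives $\|V'\|_*\leq C\epsilon^{d/2}[U]$. Hence $[V']\leq C\epsilon^d[V]$. Taking $z=V$ and using Lemma \ref{l:garding} gives
\[
(\lambda_k^2-\omega^2)\|V\|^2=-\Re q^w(U,V)\geq\big(c-C\eta-C\epsilon^d\big)\tn V^2-Ck^{2-d/2}\|V\|^2 .
\]
If $c_*$ is small, this and \eqref{eq:roots} imply
\[
\langle\NN V,V\rangle\leq\tfrac12(J/8)^{d/2}\|V\|^2 .
\]
So the components with $n\geq J/8$ carry at most half of $\|V\|^2$. On the other components $w=1$, and therefore $\|V\|^2\leq2$. It follows that $[U]\leq C\tn V\leq Ck$.

Finally, only the components of $z$ with $|\ell-k|>J$ contribute to $p^\sharp_\omega(u,z)$, and they contribute only through $q^\sharp_\omega$. On these components $w\geq\mathsf w(3J/4)$. Thus
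\[
|p^\sharp_\omega(u,z)|\leq C\,\mathsf w(3J/4)^{-1}[U][z],
\]
which proves the lemma.
\end{proof}

The truncation also produces a classically forbidden region in $x$.

\begin{lem}\label{l:agmon}
If $\epsilon$ is small, then $\|u\|_{H^1(x>\delta/2)}\leq Cke^{-k\delta^2/64}$.
\end{lem}

\begin{proof}
Let $\varphi(x)=\frac1{16}k\delta\min\big((x-\delta/4)_+,\delta/4\big)$ and $U=e^\varphi u$. Since $e^{2\varphi}u\in\VV$,
\[
0=\Re p^\sharp_\omega(u,e^{2\varphi}u)=p^0_\omega(U,U)-\int(1-x^2)(\varphi')^2|U|^2dS+\Re q^\sharp_\omega(e^{-\varphi}U,e^\varphi U).
\]
The last term is bounded by $C\delta^d(\|AU\|^2+k^2\|U\|^2)$. Hence
\begin{equation}\label{eq:ag1}
p^0_\omega(U,U)\leq\tfrac1{128}k^2\delta^2\|U\|^2_{L^2(x>\delta/4)}+Ck\|U\|^2 .
\end{equation}
On the other hand, only degrees $\ell\geq k-J$ occur in $U$. So \eqref{eq:hardy} gives
\[
p^0_\omega(U,U)\geq\int\big((k-J)^2(1+x^2)-\omega^2\big)|U|^2dS\geq\int\big(\tfrac12k^2x^2-C\epsilon k^2\delta^2\big)|U|^2dS .
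\]
For $x>\delta/4$ we have $\frac12k^2x^2\geq\frac1{32}k^2\delta^2$. Comparing the two inequalities shows that $\|U\|\leq C\|U\|_{L^2(x<\delta/4)}\leq C$. Then \eqref{eq:ag1} gives $\|AU\|\leq Ck$. This proves the lemma, since $\varphi=k\delta^2/64$ for $x>\delta/2$.
\end{proof}

From now on $\epsilon$ and $c_*$ are fixed, and constants may depend on them.

\subsection{Asymptotics of the low lying quasimodes}

\begin{prop}\label{p:szego}
The operator $\mathcal B_\gamma$ is bounded below and has discrete spectrum. For every $f\in C_c(\RR)$,
\[
\frac1{\dim\HH_k}\sum_{j\leq N_k}f\big(k^{d/2-1}(\lambda_k-\omega^\sharp_j)\big)\longrightarrow\int\tr f(\mathcal B_\gamma)\,d\gamma .
\]
\end{prop}

\begin{proof}
Put $\tilde B=\frac12k^{d/2-2}B(\lambda_k)$ and $\mathsf S=\NN^{-1/2}(\tilde B+C_1)\NN^{-1/2}$. For large $C_1$, Lemma \ref{l:garding} gives $c\leq\mathsf S\leq C$. In the basis $(e_n)$, the form $\mathcal B_\gamma$ has the matrix
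\[
\tfrac12\langle y^de_n,e_{n'}\rangle\,\hat T_\gamma(n-n'),\qquad \hat T_\gamma(j)=\frac1{2\pi}\int_0^{2\pi}T_\gamma(s)e^{-2ijs}\,ds .
\]
Let $\NN e_n=(n+1)^{d/2}e_n$ and $\mathsf S_\gamma=\NN^{-1/2}(\mathcal B_\gamma+C_1)\NN^{-1/2}$. Parts (2) and (3) of Lemma \ref{l:radial} show that $(4n)^{-d/2}\langle y^de_n,e_{n+j}\rangle\to c_j$. The Toeplitz matrix $c_{n-n'}\hat T_\gamma(n-n')$ has the symbol
\[
s\longmapsto\frac1{2\pi}\big(\EE(\gamma(\cdot+s))+\EE(\gamma(\cdot+s+\pi))\big),
\]
which is uniformly positive. The proof of Lemma \ref{l:garding} therefore gives $c\leq\mathsf S_\gamma\leq C$, after increasing $C_1$. This proves the first statement.

Fix $n$. By Lemma \ref{l:leading}, on the $n$th summand of $\CC$ we may replace $B(\lambda_k)$ by $B_0$ in the definition of $\mathsf S$, with an error $o(1)$ in norm. By \eqref{eq:Tdecay}, the blocks of the resulting operator are $O((1+|n-n'|)^{-2})$. They are multiples of
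\[
\Pi_{k-2n'}\TT\Pi_{k-2n}=\TT_{n-n'}\Pi_{k-2n},\qquad \TT_j=\frac1{2\pi}\int_0^{2\pi}e^{-2ijs}e^{is\Lambda}\TT e^{-is\Lambda}\,ds .
\]
By Egorov's theorem, $\TT_j$ has principal symbol $\hat T_\gamma(j)$. For any classical pseudodifferential operator $\mathsf A$ of order zero, $\tr(\Pi_\ell\mathsf A)/\dim\HH_\ell$ tends to the mean of its principal symbol. (To see this, average $\mathsf A$ over $SO(d)$.)

Now let $R$ be a product of factors $\mathsf S$ and $\NN^{-1}$, and let $R_\gamma$ be the same product formed with $\mathsf S_\gamma$. The preceding facts and Lemma \ref{l:radial}(3) show that the trace of the $n$th diagonal block of $R$, divided by $\dim\HH_k$, tends to $\int\langle R_\gamma e_n,e_n\rangle\,d\gamma$. Since $\sum(n+1)^{-d/2}<\infty$, dominated convergence gives
\[
\frac{\tr(\NN^{-1}R)}{\dim\HH_k}\longrightarrow\int\tr(\NN^{-1}R_\gamma)\,d\gamma .
\]
The function $1/t$ is a uniform limit of polynomials on $[c,C]$, so the same holds when factors $\mathsf S^{-1}$ are allowed. In particular, for each integer $p\geq1$,
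\[
\frac{\tr(\tilde B+C_1)^{-p}}{\dim\HH_k}=\frac{\tr(\NN^{-1}\mathsf S^{-1})^p}{\dim\HH_k}\longrightarrow\int\tr(\mathcal B_\gamma+C_1)^{-p}\,d\gamma .
\]
By the Weierstrass theorem, $\tr f(\tilde B)/\dim\HH_k\to\int\tr f(\mathcal B_\gamma)\,d\gamma$.

By \eqref{eq:roots} and Lemma \ref{l:garding}, only indices $j=O(k^{d-2})$ contribute to $\tr f(\tilde B)$ or to the sum in the proposition. For these indices $j\leq N_k$ and $\omega^\sharp_j-\lambda_k=O(k^{1-d/2})$. Cauchy's estimate and \eqref{eq:Bbound} give
\[
|\langle(B(\omega)-B(\lambda_k))v,v\rangle|\leq C|\omega-\lambda_k|\,\tn v^2 .
\]
By the min-max principle, $k^{d/2-1}(\lambda_k-\omega^\sharp_j)$ therefore differs from the $j$th eigenvalue of $\tilde B$ by $o(1)$, uniformly for these $j$.
\end{proof}

\subsection{Construction of quasimodes}

\begin{theo}\label{t:quasi}
There is a negligible $\eta_k$ such that for large $k$ there are functions $u_j\in\DOM$, $1\leq j\leq N_k$, supported in the collar, with the following properties.
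\begin{enumerate}
\item Each $u_j$ lies in a sector $L^2_\alpha$ with $|\alpha|\leq\Omega k$.
\item $\|P(\omega^\sharp_j)u_j\|\leq\eta_k$.
\item $\|\sum a_ju_j\|^2\geq c\sum|a_j|^2$ whenever the frequencies $\omega^\sharp_j$ in the sum lie in an interval of length $k^{-2d}$.
\end{enumerate}
\end{theo}

\begin{proof}
In each $\ker F(\omega^\sharp_j)$ choose a basis of eigenvectors of $-i\Phi$ which is orthonormal for the inner product $-k^{-1}\langle F'(\omega^\sharp_j)\cdot,\cdot\rangle$. This gives vectors $v_j$ with $\|v_j\|\leq1$. If $\omega^\sharp_i\neq\omega^\sharp_j$, then
\[
\langle(F(\omega^\sharp_i)-F(\omega^\sharp_j))v_i,v_j\rangle=0 .
\]
By \eqref{eq:mono}, for frequencies in an interval $I$ of length $k^{-2d}$ and any $\omega\in I$ we thus have
\[
-k^{-1}\langle F'(\omega)v_i,v_j\rangle=\delta_{ij}+O(k^{-2d}).
\]
Since $N_k\leq k^d$, property (3) holds for the $v_j$. It also holds for $v_j+v_j'$, because $v_j'\perp\CC$.

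Let $\chi$ be smooth, equal to one on $[0,1/2]$ and supported in $[0,1)$. Set $\tilde u_j=\chi(x/\delta)(v_j+v_j')$. On its support $P(\omega)$ is given by the form $p^\sharp_\omega$. We move the cutoff onto the test function, estimate the commutator by Lemma \ref{l:agmon}, and apply Lemma \ref{l:angular}. This shows that $f_j=P(\omega^\sharp_j)\tilde u_j$ is negligible in $H^{-1}$. It is supported in $x<\delta$.

It remains to make the error small in $L^2$. For fixed small $x_1$ and large $C_0$, the operator $P(0)+C_0$ is coercive on $H^1_0(\{x<x_1\})$ by Hardy's inequality. Solve $(P(0)+C_0)z_j=f_j$ in this space, so that $z_j$ is negligible in $H^1$. Put
\[
u_j=\tilde u_j-\chi(x/x_1)z_j .
\]
Then $P(\omega^\sharp_j)u_j$ is a first order operator with $O(k^2)$ coefficients applied to $z_j$. This proves (2). The difference $u_j-(v_j+v_j')$ is negligible in $L^2$, which proves (3). Every step commutes with $\Phi$, and only degrees $\ell\leq k$ occur in $v_j$. This proves (1).
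\end{proof}

\subsection{Black holes with a rotation}\label{s:rot}

A rotational symmetry provides an exact lower bound on the angular momentum. In that case the argument of \cite{G14,HS14} applies on a fixed collar, and no sign condition on $\EE$ is needed.

\begin{prop}\label{p:rot}
Suppose $X$ has a nonzero rotation $Z$, with $Z=\Phi$ if $\Phi\neq0$. For large $k$ there are $\omega\in(k-1,\lambda_k+1)$ and a unit vector $u\in\DOM\cap L^2_\alpha$, with $|\alpha|\leq\Omega k$, such that $\|P(\omega)u\|\leq e^{-k/C}$.
\end{prop}

\begin{proof}
The eigenvalue $k\max_Y|Z|$ of $-iZ$ occurs in $\HH_k$, but not in $\HH_\ell$ for $\ell<k$. We work in the corresponding eigenspace of $H^1_0(\{x<x_1\})$, where $\|\nabla_\theta u(x)\|\geq k\|u(x)\|$ for each $x$. Let $\varphi(x)$ be Lipschitz with $|\varphi'|\leq k$, and put $U=e^\varphi u$. Since $d>2$, for small $x_1$ the error $q_\omega$ is absorbed by the centrifugal term and by Hardy's inequality:
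\begin{multline*}
\Re(p^0_\omega+q_\omega)(u,e^{2\varphi}u)\\
\geq\int\Big(cx^2|\nabla U|^2+\big(k^2-\omega^2+\tfrac14k^2x^2-(\varphi')^2-C\big)|U|^2\Big)dS .
\end{multline*}
Taking $\varphi=0$ shows that the lowest eigenvalue of $p^0_\omega+q_\omega$ is positive at $\omega=k-1$. It is negative at $\omega=\lambda_k+1$. To see this, test with a cutoff of an element of $\phi_{0,k}\otimes\HH_k$, on which $q_\omega=O(k^{2-d/2})$ by Lemma \ref{l:radial}(1). So the lowest eigenvalue vanishes at some $\omega$ in between, and the eigenfunction solves $P(\omega)u=0$ in $x<x_1$.

Now take $\varphi=\frac1{16}kx_1\min((x-x_1/4)_+,x_1/4)$. As in Lemma \ref{l:agmon}, we obtain $\|u\|_{H^1(x>x_1/2)}\leq e^{-k/C}\|u\|$. A cutoff in $x$ completes the proof.
\end{proof}

\section{Existence of resonances}\label{s:res}

\subsection{The Green function}\label{s:green}

We now use co-rotating coordinates, and norms are taken on $X$. We need two known facts.

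The first is well-posedness \cite[Sections 2--3]{War}. Let $a,a'$ be constants. For data in $H^1_Y\times L^2$ and a source in $L^1_{\rm loc}([0,\infty);L^2)$, the operator $-\Box_{\bar g}+W+a\partial_t+a'$ has a unique forward solution in $C([0,\infty);H^1_Y)\cap C^1([0,\infty);L^2)$. This solution obeys the usual energy inequalities. (For $\nu>0$, Hardy's inequality identifies the twisted Dirichlet space of \cite{War} with $x^{(d-1)/2}H^1_Y$.)

The second is the redshift effect \cite[Theorem 7.1]{DR}. Since the surface gravity is positive, there is a stationary future timelike vector field $K_1$, equal to $K$ away from the horizon, such that the divergence of its energy current is positive definite in the first derivatives near the horizon.

\begin{prop}\label{p:green}
There is $\tau_0\in(0,1]$ such that $\hat P(\sigma):\DOM\to L^2$ has a meromorphic inverse in $\Im\sigma>-\tau_0$, with poles of finite multiplicity. Its norm on $L^2$ satisfies the following bounds.
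\begin{enumerate}
\item $\|\hat P(\sigma)^{-1}\|\leq C/\Im\sigma$ for $\Im\sigma>0$ and $|\sigma|\geq C$.
\item Let $\sigma_0\in[k/C,Ck]$ with $k$ large. Then $\|\hat P(\sigma)^{-1}\|\leq\exp(k^{d+4})$ for $|\sigma-\sigma_0|\leq\tau_0/4$, outside a union of $O(k^{d+2})$ discs of radius $e^{-2k}$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the damped equation $(-\Box_{\bar g}+W+\partial_t+C_0)u=0$. Its $K$-energy is
\[
E_0=\tfrac12\int_X\big(-\bar g^{tt}|u_t|^2+\bar g^{ij}\partial_iu\,\partial_j\bar u+(W+C_0)|u|^2\big),
\]
where $i,j$ are spatial indices. The matrix $\bar g^{ij}$ is positive definite away from $\Sigma$, because $K$ is timelike there. For large $C_0$, Hardy's inequality shows that $E_0$ controls $\|u\|^2+\|u_t\|^2$, as well as the $H^1$ norm away from $\Sigma$. The $K_1$-energy $E_1$ is comparable to $\|u\|_{H^1}^2+\|u_t\|^2$. The fluxes through the horizon are nonnegative, so
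\[
E_0'\leq-\|u_t\|^2,\qquad E_1'\leq-cE_1+CE_0 .
\]

Next multiply the equation by $\bar u$. The flux through the horizon is now a time derivative of a weighted integral of $|u|^2$ over $\Sigma$, since the normal to the horizon is $K$. We obtain a quadratic quantity $I$ with
\[
I'\leq-2E_0+C\|u_t\|E_1^{1/2},\qquad |I|\leq C\|u\|E_1^{1/2}.
\]
The second bound uses the trace inequality $\|u\|^2_{L^2(\Sigma)}\leq C\|u\|\|u\|_{H^1}$. For small $\eta$ and large $C_\eta$, the quantity $\eta E_1+I+C_\eta E_0$ is comparable to $E_1$, and its derivative is at most $-c\eta E_1/2$. Hence solutions of the damped equation decay exponentially.

By the Laplace transform, for some $\tau_0>0$ the operator $\hat P(\sigma)-i\sigma+C_0$ has a right inverse $\tilde R(\sigma):L^2\to H^1_Y$ which is holomorphic and uniformly bounded in $\Im\sigma>-\tau_0$. It is also a left inverse on $\DOM$, since an element of the kernel would give a solution which decays too slowly. Thus
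\[
\hat P(\sigma)\tilde R(\sigma)=1-G(\sigma),\qquad G(\sigma)=(C_0-i\sigma)\tilde R(\sigma),
\]
where $G(\sigma)$ is compact. In particular $\hat P(\sigma)$ is Fredholm of index zero.

For $u\in\DOM$ and $\Im\sigma>0$, apply the $K$-energy inequality of the undamped equation to $e^{-i\sigma t}u$. This gives
\[
\Im\sigma\,(c|\sigma|^2-C_0)\|u\|^2\leq|\sigma|\,\|\hat P(\sigma)u\|\,\|u\| ,
\]
which proves (1). Meromorphy now follows from the analytic Fredholm theorem.

For (2), let $p=d+1$ and $\sigma_*=\sigma_0+i\tau_0/4$. Since $G$ maps into $H^1$, its singular values are $O(kj^{-1/d})$ for $|\sigma-\sigma_*|\leq\tau_0$. So the regularized determinant $D(\sigma)=\det_p(1-G(\sigma))$ is holomorphic there, and by \cite[Section XI.9]{DS},
\[
|D(\sigma)|\leq e^{Ck^p},\qquad \|(1-G(\sigma))^{-1}\|\leq e^{Ck^p}|D(\sigma)|^{-1}.
\]
At $\sigma_*$, the operator $(1-G)^{-1}=1+(C_0-i\sigma)\hat P^{-1}$ has norm $O(k)$ by (1). So the eigenvalues of $G(\sigma_*)$ are at distance at least $c/k$ from $1$. At most $Ck^p$ of them have modulus greater than $1/2$. The product formula for $\det_p$ then gives $\log|D(\sigma_*)|\geq-Ck^p\log k$.

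By Jensen's formula, $D$ has $O(k^{p+1})$ zeros in $|\sigma-\sigma_*|\leq3\tau_0/4$. Factoring them out and applying Harnack's inequality gives $\log|D|\geq-Ck^{p+2}$ at all points of $|\sigma-\sigma_*|\leq\tau_0/2$ which are at distance at least $e^{-2k}$ from the zeros. This proves (2).
\end{proof}

\subsection{From quasimodes to resonances}

Let $\mathcal L\subset L^2(X)$ be a closed subspace whose orthogonal projection commutes with $\hat P(\sigma)$, such as a sector. The following is a version of the argument in \cite{TZ,Ste}. Put $N=3d+9$.

\begin{prop}\label{p:TZ}
Let $k$ be large, $e^{-k}\leq\eta\leq k^{-2N}$ and $n\leq k^d$. Suppose that $\sigma_1,\dots,\sigma_n\in[k/C,Ck]$ and $u_1,\dots,u_n\in\DOM\cap\mathcal L$ satisfy
\[
\|\hat P(\sigma_j)u_j\|\leq\eta,\qquad \Big\|\sum a_ju_j\Big\|^2\geq c\sum|a_j|^2\quad\text{for all }a\in\mathbb C^n .
\]
Then $\hat P(\sigma)^{-1}|_{\mathcal L}$ has at least $n$ poles, counted with multiplicity, in the union of the discs $|\sigma-\sigma_j|<k^N\eta$.
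\end{prop}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of the ranges of all polar coefficients at the poles in this union. These ranges are spanned by Jordan chains, so the rank of $\Pi$ is at most the total multiplicity. The function
\[
R(\sigma)=(1-\Pi)\hat P(\sigma)^{-1}|_{\mathcal L}
\]
is holomorphic in the union.

Put $L=k^{d+4}$ and $r=k^dL\eta$, and consider the rectangle
\[
|\Re\sigma-\sigma_j|\leq Lr,\qquad -r\leq\Im\sigma\leq r/L .
\]
Its $r$-neighborhood lies in the $j$th disc. The connected components of the exceptional set in Proposition \ref{p:green}(2) have diameter less than $r$. By the maximum principle, $\|R\|\leq e^L$ on the whole rectangle. On the top side, $\|R\|\leq CL/r$ by Proposition \ref{p:green}(1).

Multiply $R$ by $\exp\big(-iL(\sigma-\sigma_j)/r-(\sigma-\sigma_j)^2/r^2\big)$. This factor has modulus at most $e^{1-L}$ on the bottom side, $e^{2-L^2}$ on the vertical sides, and $e^2$ on the top side. The maximum principle then gives $\|R(\sigma_j)\|\leq CL/r$. Therefore
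\[
\|(1-\Pi)u_j\|=\|R(\sigma_j)\hat P(\sigma_j)u_j\|\leq Ck^{-d}.
\]
It follows that $\|(1-\Pi)u\|\leq Ck^{-d/2}\|u\|$ on the span of the $u_j$. So $\Pi$ is injective on this span, and its rank is at least $n$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{t:delay}, the results of Section \ref{s:quasi} apply. Take the quasimodes of Theorem \ref{t:quasi}, and increase $\eta_k$ if necessary so that $\eta_k\geq e^{-k}$. Fix a sector $L^2_\alpha$ which contains some of them. By \eqref{eq:shift}, these are quasimodes for $\hat P$ at the frequencies
\[
\sigma_j=\omega^\sharp_j-\alpha\in[(1-\Omega)k,3k].
\]
The union of the discs $|\sigma-\sigma_j|<k^N\eta_k$ splits into connected components of diameter at most $2k^{N+d}\eta_k\leq k^{-2d}$. By Theorem \ref{t:quasi}(3) and Proposition \ref{p:TZ}, each component contains at least as many poles as it contains frequencies $\sigma_j$.

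Doing this in every sector, we assign to each $j\leq N_k$ its own quasinormal mode $\omega_{k,j}$, with
\[
|\omega_{k,j}-\omega^\sharp_j|\leq2k^{N+d}\eta_k .
\]
The right hand side is negligible, and $\Im\omega_{k,j}\leq0$ by Proposition \ref{p:green}(1). The bound on the real parts follows from \eqref{eq:roots}, and the limit law follows from Proposition \ref{p:szego}. The last statement follows from Propositions \ref{p:rot} and \ref{p:TZ} with $n=1$.
\end{proof}

\subsection{Decay rates and frequency shifts}

Let $E(u;t)=\|u(t)\|_{H^1}^2+\|Ku(t)\|^2$ be the nondegenerate energy.

\begin{cor}\label{cor:decay}
Let $g$ be as in the Main Theorem and let $s\geq0$ be an integer. Suppose that
\[
E(u;t)\leq\Theta(t)\sum_{i\leq s}E(K^iu;0)
\]
for all solutions for which the right hand side is finite. Then $t^a\Theta(t)\to\infty$ for every $a>0$. If $h$ is analytic, then $\Theta(t)\geq c(\log t)^{-2sd/(d-2)}$ for large $t$. If $X$ has a nonzero rotation, then $\Theta(t)\geq c(\log t)^{-2s}$ for large $t$.
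\end{cor}

\begin{proof}
Inserting the mode solutions gives $\Theta(t)\geq ck^{-2s}e^{-2t\eta_k}$ for all large $k$. In the last case, $\eta_k$ can be replaced by $e^{-k/C}$. Now choose $k$ to be a small power of $t$ in the first case, of order $(\log t)^{d/(d-2)}$ in the second, and of order $\log t$ in the third, so that $t\eta_k\leq1$.
\end{proof}

\begin{cor}\label{cor:SAdS}
Consider Schwarzschild--AdS in any dimension $d\geq3$, and fix $n\geq0$. For large $\ell$ there is a quasinormal mode of angular momentum $\ell$ with negligible imaginary part and
\[
\Re\omega_{n,\ell}=\ell+2n+\nu+\frac d2-\frac\mu2\langle y^de_n,e_n\rangle\,\ell^{-(d-2)/2}+o(\ell^{-(d-2)/2}).
\]
\end{cor}

\begin{proof}
Take $k=\ell+2n$. The operator $B(\omega)$ commutes with $SO(d)$, so it is a scalar on $\phi_n\otimes\HH_\ell$. We may take $\TT=\mu$. By Lemmas \ref{l:leading} and \ref{l:radial}(3), the scalar equals $\mu k^{2-d/2}(\langle y^de_n,e_n\rangle+o(1))$. The corresponding root of $F$ has the stated expansion, and by \eqref{eq:roots} its index is less than $N_k$. Now apply Proposition \ref{p:TZ}, with $\mathcal L$ the space of functions of angular momentum $\ell$.
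\end{proof}

For $d=3,4$ this coefficient agrees with the one computed in \cite{G14}. For all $d$ it gives the power law which was found numerically in \cite{DHMS} and later obtained by formal perturbation theory in \cite{FKW,KNP}.

\end{document}
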